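\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Sph{{\mathbb S}}
\def\al{\alpha}
\def\ga{\gamma}
\def\de{\delta}
\def\ep{\varepsilon}
\def\ka{\kappa}
\def\si{\sigma}
\def\Si{\Sigma}
\def\ph{\varphi}
\def\CA{\mathcal{A}}
\def\CE{\mathcal{E}}
\def\CF{\mathcal{F}}
\def\CI{\mathcal{I}}
\def\CR{\mathcal{R}}
\def\II{\mathrm{II}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title{Closed minimal submanifolds in manifolds without conjugate points
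\thanks{Mathematics Subject Classification: 53C22 (Primary), 53C42, 58E20, 37D40 (Secondary).}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A complete simply connected manifold without conjugate points has no closed
geodesic. We show that the absence of conjugate points forbids no other kind of
closed minimal submanifold: every closed Riemannian manifold of dimension at
least two is isometric to a minimal submanifold of such a space
(Theorem~\ref{th-main}). Spheres occur as strictly stable hypersurfaces. In
particular, there is a nonconstant harmonic map from the round two-sphere to a
closed three-manifold with Anosov geodesic flow.

We also prove that, in dimension at least three, every simple metric is a limit,
in $W^{1,p}$ for all finite $p$, of simple metrics containing a minimal
hypersphere (Theorem~\ref{th-dense}). This fails for $p=\infty$.

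The construction combines a random vector field with a conformal factor which is
self-convex in the sense of Beltr\'an, Dedieu, Malajovich and Shub.
\end{abstract}

\section{Introduction}

Let $(M,g)$ be a smooth Riemannian manifold of dimension $n$ and let
$\si:[t_0,t_1]\to M$ be a unit speed geodesic. For a piecewise smooth normal
vector field $J$ along $\si$, vanishing at both ends, the {\bf index form} is
\[
\CI(J)=\int_{t_0}^{t_1}\bigl(|\nabla_tJ|^2-\CR(J)\bigr)\,dt,
\qquad \CR(J)=\langle R(J,\dot\si)\dot\si,J\rangle .
\]
The manifold has {\bf no conjugate points} when all these forms are positive
definite. If it is also complete and simply connected, then it is diffeomorphic
to $\R^n$ and each of its geodesics is minimizing. The compact counterpart of
such a space is a {\bf simple manifold}: a compact connected manifold with
strictly convex boundary and no conjugate points, in which every geodesic
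reaches the boundary in finite time.

These spaces contain no closed geodesic. Can they contain a closed minimal
submanifold of higher dimension? More generally, must a harmonic map from a
closed simply connected manifold to a complete manifold without conjugate points
be constant? The following theorem answers both questions.

\begin{theorem}\label{th-main}
Let $S$ be a closed Riemannian manifold of dimension $d\ge2$ which admits a
smooth embedding in the sphere $\Sph^{n-1}$. Then $S$ is isometric to an
embedded minimal submanifold of each of the following:
\begin{enumerate}
\item the interior of a simple manifold of dimension $n$;
\item an embedded ball in a closed $n$-manifold whose geodesic flow is Anosov,
and which therefore has no conjugate points;
\item $\R^n$, with a complete metric without conjugate points.
\end{enumerate}
If $S$ is diffeomorphic to $\Sph^{n-1}$, the hypersurface so obtained is
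strictly stable.
\end{theorem}

By Whitney's theorem, $n=2d+1$ is always allowed. Every Riemannian two-sphere
occurs with $n=3$, and every closed orientable surface with $n=4$. A minimal
isometric immersion is harmonic, so \emph{every} closed Riemannian manifold of
dimension at least two has a nonconstant null-homotopic harmonic map to some
closed manifold without conjugate points. For $d=1$ this is impossible. In
codimension one we obtain only spheres, and we leave open which other
hypersurfaces occur.

The classical results point the other way, and they rest on convexity. A
harmonic map from a closed manifold to a region carrying a strictly convex
function is constant (Gordon \cite{Gordon}). This covers simply connected
targets without focal points; see \cite[Lemma 2.1]{PSUZ}. Gulliver
\cite{Gulliver} showed that a manifold without conjugate points may have focal
points. The question for targets without conjugate points goes back to the
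problem list of Eells and Lemaire \cite{EL}, and Burns \cite{Burns} proved
constancy when the target is a surface. (These last two attributions are from
memory.)

The closest work is that of Amar \cite{Amar}, Lam \cite{Lam} and Jia
\cite{Jia}, who have recently constructed simple manifolds with no strictly
convex foliation. We have seen only parts of \cite{Amar,Lam}, and we know
\cite{Jia} through the bibliography of \cite{Yi}. To our knowledge they do not
produce closed minimal hypersurfaces. Amar stresses that convexity is tested
point by point, whereas simplicity is tested by integrals, and we exploit the
same gap. Minimality, however, asks for much more than a failure of convexity.
A closed hypersurface obstructs convex functions as soon as it has one concave
direction at each point, and its second fundamental form may well stay positive
on average. To make it minimal one has to remove the average too.

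\bigskip
\noindent{\bf Motivation:}
One would like to know which properties of nonpositive curvature follow from
the uniqueness of geodesics alone. The absence of harmonic spheres is among the
most useful of them, because it excludes bubbling for harmonic maps.
Theorem~\ref{th-main} shows that it does not follow, even when the geodesic flow
is Anosov.

A second reason comes from inverse problems, where a metric is recovered from
boundary data layer by layer along a strictly convex foliation \cite{SUV,PSUZ}.
After \cite{Amar,Lam,Jia} one could still hope that simple manifolds have a
weaker form of convexity, such as a mean convex foliation. We show that this
fails for a dense set of simple metrics (Theorem~\ref{th-dense} and
Corollary~\ref{cor-mean}).

\bigskip
\noindent{\bf Outline of the paper}

We use a notion of Beltr\'an, Dedieu, Malajovich and Shub
\cite{BDMS1,BDMS2}. They call a conformal factor $\al$ self-convex when
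$\log\al$ is convex along the geodesics of the metric that $\al$ itself
defines, and they prove this property for the inverse square of the distance to
the singular matrices. In {\bf Section 2} we observe that a factor of this kind
turns a collar whose leaves are far from convex into one with a strictly convex
boundary. The convexity of $\log\al$ will also pay for the positive curvature
that we have to introduce. Part of the proof resembles
\cite[Section 5]{BDMS2}: we compare a geodesic with a geodesic of a submanifold by
projecting it, and then assemble the resulting local inequalities. No theorem of
those papers is needed.

In {\bf Section 3} we construct a divergence free vector field whose integral
along every geodesic resembles a random walk (Theorem~\ref{th-field}). The main
point is that a random walk cannot return many times to a level without also
rising above it.

In {\bf Section 4} we use this field to change a simple metric in a thin collar
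of the boundary, so that the old boundary becomes minimal. A layer of very
large positive curvature appears. The height of a nearly tangent geodesic is
close to a random walk plus a parabola, and so a short piece of geodesic spends
little time in that layer.

In {\bf Section 5} we assemble the short pieces and prove that the new metric
is simple (Theorem~\ref{th-simple}). Theorem~\ref{th-main} follows in
{\bf Section 6}, and the density theorem in {\bf Section 7}. An appendix
contains a standard estimate for the index form.

\section{Collars, and self-convex conformal factors}

\subsection{Geodesics and curvature in a collar}

Let $\Si$ be a closed manifold and consider a metric $g=dr^2+k_r$ on the
product of $\Si$ with an interval. We write
\[
\nu=\partial_r,\qquad A=\tfrac12\partial_rk_r=\Hess r,\qquad H=\tr_{k_r}A
\]
for the unit normal, the second fundamental form and the mean curvature of the
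leaves. A unit speed geodesic $\si(t)=(x(t),r(t))$, with $v=\dot x$, satisfies
\begin{equation}\label{eq-geod}
\ddot r=A(v,v),\qquad
\ddot x^i+\Gamma^i_{jl}(k_r)v^jv^l=-2\dot r\,(k_r^{-1}Av)^i .
\end{equation}
For $J\perp\dot\si$ write $J=\ph\nu+J^\top$, with $J^\top$ tangent to the leaf,
and put
\begin{equation}\label{eq-Y}
Y=\ph v-\dot rJ^\top .
\end{equation}
Then $J\wedge\dot\si=\nu\wedge Y+J^\top\wedge v$. The two terms are orthogonal,
so each has norm at most $|J|$. The Riccati, Codazzi and Gauss equations give
\begin{equation}\label{eq-curv}
\bigl|\CR(J)+(\partial_rA)(Y,Y)\bigr|
\le C(n)\bigl(|A|^2+|\nabla^{k_r}A|+|R^{k_r}|\bigr)|J|^2 .
\end{equation}
Since $\partial_rH=-|A|^2-\mathrm{Ric}(\nu,\nu)$, the second variation of the
area of a minimal leaf is $\int(|\nabla f|^2+(\partial_rH)f^2)$. Such a leaf is
therefore {\bf strictly stable}, meaning that this form is positive definite,
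if $\partial_rH>0$ on it.

\subsection{Self-convexity}

\begin{definition}[\cite{BDMS1,BDMS2}]
A positive function $\al$ on a Riemannian manifold with metric $\bar g$ is
{\bf self-convex} if $\log\al$ is convex along all geodesics of $\al\bar g$.
\end{definition}

Suppose that $\bar g=d\tau^2+\bar k_\tau$ and that $\al=e^{2u}$ depends on
$\tau$ only. In the variable $r$ given by $dr=e^ud\tau$ we have
$\al\bar g=dr^2+e^{2u}\bar k$. We regard $u$ and $\bar k$ as functions of $r$.

\begin{lemma}\label{lem-selfconvex}
In a region where $\partial_r^2u\ge0$ and
$\partial_ru>\|\frac12\partial_r\bar k\|$ (the operator norm with respect to
$\bar k$), the factor $\al$ is self-convex and the leaves are strictly convex
for $\al\bar g$.
\end{lemma}

\begin{proof}
We have $A=e^{2u}\bigl((\partial_ru)\bar k+\frac12\partial_r\bar k\bigr)>0$, and
hence $\Hess u=(\partial_r^2u)\,dr^2+(\partial_ru)A\ge0$.
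\end{proof}

No convexity of the leaves for $\bar g$ is required. When $\al$ is a multiple of
the inverse square of the distance to a leaf, as for the condition metric of
\cite{BDMS1,BDMS2}, the function $u$ is affine in $r$. We shall use a convex
$u$, which allows the factor to be switched on smoothly.

\subsection{Scales}

Everything below depends on one large integer $N$. We set
\begin{equation}\label{eq-scales}
\begin{gathered}
\ga=N^{-11},\qquad \eta=N^{-9},\qquad T=N^{8},\qquad V=N^{14},\qquad D=N^{26},\\
\ep=e^{-\sqrt N},\qquad \de=\ep^2/\ga .
\end{gathered}
\end{equation}
The letter $C$ denotes positive constants independent of $N$, and $O^*(b)$
denotes a quantity of norm at most $N^Cb$. Thus $O^*(\ep)$ is smaller than any
fixed power of $1/N$. All statements are for $N$ large enough, and all estimates
are uniform in the points, geodesics and vector fields involved. The Lebesgue
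measure of $I\subset\R$ is written $|I|$.

\section{Random walks along all geodesics}

Let $(\Si,h)$ be a closed Riemannian manifold of dimension $m$, and let
$S\subset\Si$ be a closed embedded minimal submanifold of dimension $d$, with
$2\le d\le m$. The case $S=\Si$ is included. For a vector field $X$ on $\Si$,
let $\dv_SX$ be the function on $S$ given by the trace of $\nabla X$ over $TS$.
For a unit speed geodesic $c$ of $\Si$ let
\[
W_c(s)=\ep^{-1}\int_0^s h(X,\dot c)(\ep\tau)\,d\tau .
\]

\begin{theorem}\label{th-field}
There is a constant $C_0$ such that, for every large $N$, there exists a smooth
vector field $X$ on $\Si$ with
\[
\dv_SX=0,\qquad |\nabla^jX|\le C_0\,\ep^{1-j}\quad(0\le j\le3),
\]
and with the following properties for every unit speed geodesic $c$.
\begin{enumerate}
\item[(i)] $|W_c(s)|\le C_0\sqrt{Ns}$ for $0\le s\le T$.
\item[(ii)] Let $0\le s_1\le T$, and let $q$ be a polynomial of degree at most
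two with $|q''|\le N^{-9}$. If $W_c+q\le3$ on $[0,s_1]$, then
\[
\bigl|\{s\in[0,s_1]: W_c(s)+q(s)\ge-3\}\bigr|\le C_0N .
\]
\end{enumerate}
\end{theorem}

For the rest of this section we use the metric $\hat h=\ep^{-2}h$, and geodesics
have unit speed for $\hat h$. The required bounds become $|\nabla^jX|\le C_0$,
and $W_c(s)=\int_0^s\hat h(X,c')$. The curvature of $\hat h$ is $O(\ep^2)$, and
its geodesic segments of length $3T$ are minimizing.

\subsection{Building blocks}

\begin{lemma}\label{lem-blocks}
There is a finite family of smooth vector fields $X_i$ on $\Si$ such that:
\begin{enumerate}
\item[(a)] $\dv_SX_i=0$ and $|\nabla^jX_i|\le C$ for $0\le j\le3$;
\item[(b)] each support has diameter at most $5$, and each ball of radius $10$
meets at most $C$ supports;
\item[(c)] for each geodesic $c$ and each $s$ there is an $i$ such that
$\supp X_i$ lies in the open ball of radius $4$ about $c(s)$ and
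$\bigl|\int_{s-4}^{s+4}\hat h(X_i,c')\bigr|\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the smooth vector fields $Z$ on $\R^m$, with compact support in
$\{|y|<2\}$, such that $\sum_{a\le d}\partial_aZ^a=0$. Given a line $y_0+se$
with $|y_0|\le1$ and $|e|=1$, one of them has
$\int\langle Z(y_0+se),e\rangle\,ds\ne0$. To see this, let $\psi_0\ge0$ be a
bump function, positive at $y_0$. If $e^b\neq0$ for some $b>d$, take
$Z=\psi_0\partial_b$. Otherwise $e\in\R^d$. Since $d\ge2$, there is a unit
vector $f\in\R^d$ orthogonal to $e$, and we take
\[
Z=(\partial_f\psi)\,e-(\partial_e\psi)\,f,
\qquad \psi=\langle y-y_0,f\rangle\,\psi_0 .
\]
The set of pairs $(y_0,e)$ is compact. Hence there are finitely many such
fields $Z_1,\dots,Z_K$ such that, on each of these lines, at least one of the
$K$ integrals has absolute value at least $2$.

Take a maximal $1$-separated subset of $\Si$. Around each of its points $x$
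choose coordinates $y$, $|y|\le10$, centered at $x$, as follows. If $x$ is at
distance more than $20$ from $S$, take normal coordinates and put $\varpi=1$.
Otherwise take Fermi coordinates of $S$ based at the point of $S$ nearest to
$x$, and translate them. In this case $S$ is given by fixing
$y^{d+1},\dots,y^m$, and the fields $\partial_b$, $b>d$, are normal to $S$. We
then let $\varpi(y^1,\dots,y^d)$ be the density of the volume of $S$. As
$N\to\infty$, the coefficients of $\hat h$ tend to $\de_{ab}$ and $\varpi$ tends
to $1$, with all derivatives and uniformly in $x$.

The $X_i$ are the fields $\varpi^{-1}Z_1,\dots,\varpi^{-1}Z_K$ in all these
charts. The tangential part of $\varpi^{-1}Z$ has divergence
$\varpi^{-1}\sum_{a\le d}\partial_aZ^a=0$ on $S$. Its normal part does not
contribute to $\dv_S$, because $S$ is minimal. This gives (a), and (b) follows
by comparing volumes. For (c), choose a center at distance at most $1$ from
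$c(s)$. In its chart, $c|_{[s-4,s+4]}$ is uniformly $C^1$-close to a segment of
one of the lines considered above.
\end{proof}

\subsection{Random signs}

Let $X=\sum\xi_iX_i$, where the $\xi_i=\pm1$ are independent and uniformly
distributed. For every choice of signs, $\dv_SX=0$ and $|\nabla^jX|\le C_1$ for
$j\le3$, with a constant $C_1$. In particular $|W_c'|\le C_1$.

\begin{lemma}\label{lem-prob}
There is a constant $L$ with the following property. Fix a geodesic $c$ and a
polynomial $q$ with $|q'|\le1/20$ on $[0,2T]$, and put $F=W_c+q$. Outside an
event of probability at most $e^{-N/C}$:
\begin{enumerate}
\item $|W_c(\ka)|\le\sqrt{N\ka}$ for all integers $0\le\ka\le T$;
\item if $s_1\le T$ and $F\le4$ on $[0,s_1]$, then
$|\{s\in[0,s_1]:F(s)\ge-4\}|\le LN$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem-blocks}, $W_c(\ka)=\sum\xi_ib_i$ with $|b_i|\le C$, and at
most $C\ka$ of the $b_i$ are nonzero. Hoeffding's inequality \cite{Hoeffding},
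\[
\Pr\Bigl(\bigl|\textstyle\sum\xi_ib_i\bigr|>\lambda\Bigr)
\le2\exp\Bigl(-\lambda^2\big/\bigl(2\textstyle\sum b_i^2\bigr)\Bigr),
\]
shows that the first assertion fails with probability at most $2Te^{-N/C}$.

Let $L=10l$, with an integer $l$ to be chosen. For an integer $\ka\in[0,T]$,
call an index $i$ \emph{old} if $\supp X_i$ meets $c([0,\ka])$, and \emph{new}
otherwise. Let $\CF_\ka$ be the $\si$-algebra generated by the old signs. It
increases with $\ka$ and it determines $F$ on $[0,\ka]$. Write now
\[
W_c(\ka+L)-W_c(\ka)=\sum\xi_ib_i .
\]
If $i$ is old and $b_i\ne0$, then $\supp X_i$ meets the ball of radius $10$
about $c(\ka)$. So the old terms contribute at most a constant $C_2$ in absolute
value, independently of $l$. At most $CL$ new indices have $b_i\ne0$.
Lemma~\ref{lem-blocks}(c), applied at $s=\ka+5,\ka+15,\dots,\ka+L-5$, gives $l$
distinct new indices with $|b_i|\ge1$. Conditionally on $\CF_\ka$, with
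probability at least $\pi_0=2^{-CL}$ all new terms are nonnegative, and then
\[
F(\ka+L)-F(\ka)\ge l-C_2-L/20=l/2-C_2 .
\]
Put $C_3=C_1+5$ and fix $l$ so that $l/2-C_2-C_3>4$.

Let $\tau_1$ be the first integer in $[0,T]$ at which $F\ge-C_3$, and let
$\tau_{j+1}$ be the first such integer in $[\tau_j+L,T]$. The value is $\infty$
if there is none. Let $\CA_j$ be the event that $\tau_j<\infty$ and that
$F(\tau_i+L)\le4$ for all $i\le j$, and let $\CA_0$ be the sure event. The event
$\CA_{j-1}\cap\{\tau_j=\ka\}$ belongs to $\CF_\ka$. By the previous paragraph,
$\Pr(\CA_j)\le(1-\pi_0)\Pr(\CA_{j-1})$. Hence $\Pr(\CA_N)\le(1-\pi_0)^N$.

Suppose that $\CA_N$ does not occur and that $F\le4$ on $[0,s_1]$. Then
$\tau_{N+1}>s_1$. If $s\le s_1$ and $F(s)\ge-4$, then
$F(\lfloor s\rfloor)\ge-C_3$, so $s$ lies in one of the intervals
$[\tau_j,\tau_j+L)$ with $j\le N$. This proves the second assertion.
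\end{proof}

\subsection{Proof of Theorem \ref{th-field}}

Choose a set of at most $N^C\ep^{-m}$ geodesics whose initial vectors are
$T^{-3}$-dense in the unit tangent bundle of $\hat h$, for the Sasaki metric.
Since the curvature is $O(\ep^2)$, the geodesic flow up to time $T$ has
Lipschitz constant at most $CT$. Thus for every geodesic $c$ there is a chosen
geodesic $\tilde c$ such that, whatever the signs,
\[
|W_c-W_{\tilde c}|\le CT^2\,T^{-3}\le\tfrac12\quad\text{on }[0,T].
\]
Consider also the polynomials $\tilde q$ of degree at most two, with
coefficients in $T^{-3}\mathbb Z$, such that $|\tilde q(0)|\le T^2$ and
$|\tilde q'|\le1/20$ on $[0,2T]$. There are at most $N^C$ of them. Since
$N^Ce^{m\sqrt N}e^{-N/C}<1$, we can fix the signs so that the conclusions of
Lemma~\ref{lem-prob} hold for all pairs $(\tilde c,\tilde q)$.

Property (i) follows from the first conclusion and from $|W_c'|\le C_1$. For
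(ii), we may assume that the set in question is not empty, and we distinguish
two cases. Note that $q'$ varies by at most $2/N$ on $[0,2T]$.

If $|q'(0)|\le1/40$, then $|q(0)|\le3+(C_1+1)T$. Rounding the coefficients of
$q$ gives one of the polynomials $\tilde q$, with $|q-\tilde q|\le\frac12$ on
$[0,T]$. So $W_c+q$ and $W_{\tilde c}+\tilde q$ differ by at most $1$, and the
second conclusion applies.

If $|q'(0)|>1/40$, then $|q'|\ge1/50$ on $[0,T]$. Let $s<s'$ be two points of
the set. Applying (i) to the geodesic $c(s+\cdot)$ we get
\[
(s'-s)/50\le6+C\sqrt{N(s'-s)},
\]
and hence $s'-s\le CN$. \qed

\section{The metric and its geodesics}\label{sec-metric}

In this section and the next, $(M,g_0)$ is a simple manifold of dimension
$n\ge3$, with boundary $\Si$ and boundary metric $h$, and $S$ is a closed
embedded minimal submanifold of $(\Si,h)$ of dimension at least two, possibly
$\Si$ itself.

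\subsection{The construction}

A simple manifold is diffeomorphic to a ball, and it lies in the interior of a
slightly larger simple manifold \cite[Section 3.8]{PSU}. Let $(M_1,g_0)$ be such
an extension of $M$. Near $\Si$ we have $g_0=dr^2+h_r$, where $r$ is the signed
distance to $\Si$, positive outside $M$, and $h_0=h$. By strict convexity there
is $a_0>0$ such that
\[
\II:=\tfrac12\partial_rh_r|_{r=0}\ge2a_0h .
\]
From now on, norms and covariant derivatives of tensors on $\Si$ refer to $h$.
Let $X$ and $C_0$ be given by Theorem~\ref{th-field}, and let $B$ be the
symmetric tensor defined by $B(v,v)=h(\nabla_vX,v)$. Fix smooth functions
$\rho,\zeta,G$ on $\R$, independent of $N$, such that
\begin{itemize}
\item $\rho(z)=z$ for $|z|\ge1$, and $\rho(z)=z^2$ near $0$;
\item $\zeta(y)=y$ for $y\ge-1/2$, and $\zeta(y)=0$ for $y\le-3/4$;
\item $G$ is convex, $G=0$ on $(-\infty,1]$, and $G(2)=C_0+1$.
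\end{itemize}
We write $\chi=\zeta'$. By convexity $G(z)\le(z-1)G'(z)$ for $z\ge1$, so
\begin{equation}\label{eq-G}
0\le G\le G'\quad\text{on }(-\infty,2].
\end{equation}

Put $z=r/\de$ and $M_N=M\cup\{0\le z\le2\}$. We call $\{-D<z\le2\}$ the
{\bf collar}, and its complement in $M_N$ the {\bf core}. Define $g=g_0$ on the
core, and $g=dr^2+k_r$ on the collar, where
\begin{equation}\label{eq-metric}
k_r=e^{2u}\,\bar k,\qquad
\bar k=h_{\de\rho(z)}+\frac{2\de D}{\ga}\,\zeta(z/D)\,B,\qquad
u=\frac\de\ga\int_0^zG .
\end{equation}
For $z\le-3D/4$ this is again $g_0$. Since $\de=O^*(\ep^2)$, we have
\begin{equation}\label{eq-sizes}
\nabla^j(k_r-h)=O^*(\ep^{2-j})\quad(j\le2),\qquad
A=O^*(1),\qquad\nabla A=O^*(\ep^{-1}).
\end{equation}
In particular $g$ is a smooth Riemannian metric. Differentiating
\eqref{eq-metric} we find
\begin{equation}\label{eq-A}
\ga A=Q+O^*(\ep^2),\qquad
\ep^2\partial_rA=\ga\,\partial_zA=\partial_zQ+O^*(\ep^2),
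\end{equation}
where
\begin{equation}\label{eq-Q}
Q=\ga\rho'(z)\,\II+\chi(z/D)\,B+G(z)\,h .
\end{equation}

\begin{proposition}\label{prop-minimal}
The boundary of $(M_N,g)$ is strictly convex. The leaf $\{r=0\}$ carries the
metric $h$, and its submanifold $S$ is minimal in $(M_N,g)$. If $S=\Si$, then
$\partial_rH>0$ on this leaf, which is therefore strictly stable.
\end{proposition}

\begin{proof}
The function $u$ is convex. At $z=2$ we have $\ga\,\partial_ru=C_0+1$, while
$\ga\|\frac12\partial_r\bar k\|\le C_0+o(1)$. By Lemma~\ref{lem-selfconvex},
$e^{2u}$ is self-convex near the boundary, and the boundary is strictly convex.

At $r=0$, formula \eqref{eq-metric} gives exactly
\[
k_0=h,\qquad A=\ga^{-1}B,\qquad\partial_rA=2\de^{-1}\II .
\]
The mean curvature vector of $S$ has no component tangent to the leaf, because
$S$ is minimal in $(\Si,h)$. Its component along $\nu$ is
$-\tr_{TS}A=-\ga^{-1}\dv_SX=0$. Finally,
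$\partial_rH=2\de^{-1}\tr_h\II-2\ga^{-2}|B|^2>0$.
\end{proof}

\subsection{Passages through the collar}

Let $\si$ be a maximal unit speed geodesic of $(M_N,g)$, not reduced to a point.
By strict convexity it meets the boundary only at its ends. A {\bf passage} of
$\si$ is the closure of a connected component of the set of times that it spends
in the collar. An endpoint of a passage is {\bf outer} if $z=2$ there, and
{\bf inner} if $z=-D$.

On a passage we use the time $s=t/\ep$, and lengths of intervals refer to $s$.
For quantities along $\si$, a prime is $d/ds$ and a dot is $d/dt$. We keep the
notation $v=\dot x$. From \eqref{eq-geod} and \eqref{eq-A},
\begin{equation}\label{eq-z}
z''=\ga A(v,v)=Q(v,v)+O^*(\ep^2),\qquad\text{so that}\quad|z''|\le C .
\end{equation}
A passage is {\bf grazing} if $|z'|\le V$ throughout, and {\bf steep}
otherwise.

\begin{lemma}\label{lem-steep}
On a steep passage $|z'|\ge V/2$. Hence it has one inner and one outer endpoint,
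and its length is at most $CD/V$.
\end{lemma}

\begin{proof}
On an interval where $z$ is monotone, \eqref{eq-z} shows that $z'^2$ varies by
at most $CD=o(V^2)$. Apply this to the largest interval on which $z'\ne0$ around
a time where $|z'|>V$.
\end{proof}

\subsection{Projecting a grazing geodesic on $\Si$}

On a grazing passage we define
\[
w=\ep^{-1}h(X,v),\qquad P=z'-\chi(z/D)\,w,\qquad E=\{s:|z(s)|\le1\}.
\]
Note that $|w|\le C$. The function $P$ is the vertical velocity with its
oscillating part removed, and $E$ is the set of times spent in the layer where
the average convexity of the leaves has been altered.

\begin{lemma}\label{lem-project}
On a grazing passage,
\begin{equation}\label{eq-w}
\dot r=O^*(\ep),\qquad|v|=1+O^*(\ep^2),\qquad w'=B(v,v)+O^*(\ep^2).
\end{equation}
Let $s_0$ be a time of the passage, and let $c$ be the unit speed geodesic of
$(\Si,h)$ which starts at the point $x$ in the direction $v$, both taken at time
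$s_0$. If $0\le s\le T$ and $s_0+s$ belongs to the passage, then
\[
\int_{s_0}^{s_0+s}w=W_c(s)+O^*(\ep^2),\qquad
\II(v,v)\big|_{s_0+s}=\II(\dot c(0),\dot c(0))+O^*(\ep).
\]
\end{lemma}

\begin{proof}
We have $\dot r=\ep z'/\ga$ and $k_r(v,v)=1-\dot r^2$, which gives the first two
estimates. By \eqref{eq-geod} and \eqref{eq-sizes}, the covariant derivative of
$v$ for $h$ is $\nabla_tv=O^*(\ep)$. Hence
$w'=B(v,v)+h(X,\nabla_tv)=B(v,v)+O^*(\ep^2)$.

Take $s_0=0$ and use normal coordinates of $h$ at $c(0)$, in which $c$ is a
straight line. For $t\le\ep T$ the Christoffel symbols at $x(t)$ are $O^*(\ep)$,
so $\ddot x=O^*(\ep)$. It follows that $v=\dot c+O^*(\ep^2)$ and
$x=c+O^*(\ep^3)$. Since $|X|\le C_0\ep$ and $|\nabla X|\le C_0$, we get
$w=W_c'+O^*(\ep^2)$. The last estimate holds because $\II$ is a fixed smooth
tensor.
\end{proof}

Combining \eqref{eq-Q}, \eqref{eq-z} and \eqref{eq-w}, we obtain
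\begin{equation}\label{eq-P}
P'=\ga\rho'(z)\,\II(v,v)+G(z)-D^{-1}\chi'(z/D)\,z'w+O^*(\ep^2).
\end{equation}
The third term vanishes for $z\ge-D/2$, and its absolute value is always at most
$CV/D=o(\ga)$. Since $\rho'(z)=1$ outside $E$,
\begin{equation}\label{eq-Plower}
P'\ge a_0\ga+G(z)-C\ga\,\mathbf 1_E .
\end{equation}
We also note that $VT=o(D)$. Therefore
\begin{equation}\label{eq-near}
z\ge-D/2\quad\text{and}\quad z'=P+w\qquad\text{at all times within $T$ of $E$.}
\end{equation}

\begin{definition}
A subinterval $I$ of a grazing passage is a {\bf short piece} if $|I|\le T$ and
$\int_IG(z)\,ds\le\eta$. It is {\bf full} if one of these two inequalities is an
equality.
\end{definition}

\begin{proposition}\label{prop-piece}
Every short piece $I$ satisfies $|E\cap I|\le C_0N$.
\end{proposition}

\begin{proof}
Suppose not. After shrinking $I$ and shifting time, we may assume that
$I=[0,s_1]$ and $C_0N<|E\cap I|\le2C_0N$. Then \eqref{eq-near} holds on $I$. Let
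$c$ be as in Lemma~\ref{lem-project} with $s_0=0$, and put
$a=\II(\dot c(0),\dot c(0))$. By \eqref{eq-P},
\[
\int_I|P'-\ga a|\le C\ga|E\cap I|+\eta+O^*(\ep)\le2\eta .
\]
Let $q(s)=z(0)+P(0)s+\frac12\ga as^2$, so that $|q''|\le N^{-9}$. Integrating
$z'=P+w$ gives
\[
|z-W_c-q|\le2\eta T+O^*(\ep^2)\le1\quad\text{on }I.
\]
Since $z\le2$, we have $W_c+q\le3$ on $I$. On $E\cap I$ we have $W_c+q\ge-2$.
Theorem~\ref{th-field}(ii) now gives $|E\cap I|\le C_0N$, a contradiction.
\end{proof}

\section{From short pieces to whole geodesics}

Since $G(z)$ is bounded, every compact subinterval of a grazing passage can be
cut into finitely many consecutive short pieces, all of them full except
possibly the last. We use this subdivision twice.

\subsection{Leaving the collar}

\begin{lemma}\label{lem-monotone}
For $s_1\le s_2$ in a grazing passage,
\[
P(s_2)-P(s_1)\ge\tfrac12a_0\ga\,(s_2-s_1)-C\ga N .
\]
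\end{lemma}

\begin{proof}
By \eqref{eq-Plower} and Proposition~\ref{prop-piece}, the increment of $P$ on a
short piece $I$ is at least $a_0\ga|I|+\int_IG(z)-C\ga N$. We have
$C\ga N\le\min(\eta,\frac12a_0\ga T)$. So on a full piece the increment is at
least $\frac12a_0\ga|I|$. Add these inequalities over a subdivision of
$[s_1,s_2]$.
\end{proof}

\begin{proposition}\label{prop-exit}
A grazing passage has length at most $C\sqrt{D/\ga}$, and it has an outer
endpoint. Every point of $E$ is within $T$ of an outer endpoint.
\end{proposition}

\begin{proof}
Let $s_0$ be a time of the passage. Reversing time changes the sign of $P$, so
we may assume $P(s_0)\ge0$. By Lemma~\ref{lem-monotone}, for $s\ge0$ such that
$s_0+s$ is in the passage,
\begin{equation}\label{eq-rise}
z(s_0+s)-z(s_0)\ge\tfrac14a_0\ga s^2-C\ga Ns+\int_{s_0}^{s_0+s}\chi(z/D)\,w .
\end{equation}
The left side is at most $D+2$, and the integral is at least $-Cs$. Since
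$1/\ga\le\sqrt{D/\ga}$, we get $s\le C\sqrt{D/\ga}$. Taking for $s_0$ the
midpoint of an arbitrary compact subinterval gives the bound on the length.

Suppose now that $s_0\in E$. By \eqref{eq-near}, there is no inner endpoint in
$[s_0,s_0+T]$. If the passage contained this whole interval, then
\eqref{eq-rise}, Lemma~\ref{lem-project} and Theorem~\ref{th-field}(i) would
give
\[
3\ge\tfrac14a_0\ga T^2-C\ga NT-C_0\sqrt{NT}-1
=\tfrac14a_0N^5-CN^{-2}-C_0N^{9/2}-1,
\]
which is false. So there is an outer endpoint in $[s_0,s_0+T]$.

Finally, suppose that the passage begins at an inner endpoint. There $z'\ge0$.
As long as $z\le-3D/4$ we have $z''\ge a_0\ga$ by \eqref{eq-z}. So the geodesic
reaches the level $z=-3D/4$ with $P=z'\ge(a_0\ga D/2)^{1/2}$, a quantity which
tends to infinity with $N$. By Lemma~\ref{lem-monotone}, $z'\ge P-C>0$ for the
rest of the passage, and the other endpoint is outer.
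\end{proof}

\subsection{The index form on a passage}

\begin{proposition}\label{prop-index}
Let $\Pi$ be a passage, and let $J$ be a piecewise smooth normal field along it
which vanishes at its outer endpoints. Then
\[
\int_\Pi\CR(J)\,dt\le\frac CN\int_\Pi|\nabla_tJ|^2\,dt .
\]
\end{proposition}

\begin{proof}
Put $J'=\ep\nabla_tJ$ and $\CE=\int_\Pi|J'|^2ds$. We must show that
$\int_\Pi\ep^2\CR(J)\,ds\le C\CE/N$. By Lemma~\ref{lem-steep} and
Proposition~\ref{prop-exit}, $|\Pi|=O^*(1)$ and $\Pi$ has an outer endpoint. If
$\ell(s)$ is the distance from $s$ to the nearest outer endpoint, the
Cauchy--Schwarz inequality gives
\begin{equation}\label{eq-CS}
|J(s)|^2\le\ell(s)\,\CE .
\end{equation}
In particular, a term $O^*(\ep)|J|^2$ has integral $O^*(\ep)\CE$ and may be
discarded. By \eqref{eq-curv}, \eqref{eq-sizes} and \eqref{eq-A},
\[
\ep^2\CR(J)=-(\partial_zQ)(Y,Y)+O^*(\ep)|J|^2,
\]
with $Y$ as in \eqref{eq-Y}. It is thus enough to prove
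\begin{equation}\label{eq-goal}
\int_\Pi(\partial_zQ)(Y,Y)\,ds\ge-C\CE/N .
\end{equation}

Suppose first that $\Pi$ is steep. Where $z\ge-1$ we have $|\partial_zQ|\le C$
and $\ell\le6/V$. Elsewhere $|\partial_zQ|\le C/D$ and $\ell\le CD/V$. By
\eqref{eq-CS}, the absolute value of the integral is at most
$C(V^{-2}+DV^{-2})\CE\le CN^{-2}\CE$.

Suppose now that $\Pi$ is grazing, and recall that $\ph=\langle J,\nu\rangle$.
By \eqref{eq-w}, $Y=\ph v+O^*(\ep)|J|$, and
\begin{equation}\label{eq-three}
(\partial_zQ)(Y,Y)\ge
D^{-1}\chi'(z/D)\,w'\ph^2+\bigl(G'(z)-C\ga\mathbf 1_E\bigr)\ph^2-O^*(\ep)|J|^2 .
\end{equation}
Since $\nabla\nu=A=O^*(1)$, we have $\ph'=\langle J',\nu\rangle+O^*(\ep)|J|$, and
so $\int_\Pi\ph'^2\le2\CE$.

We integrate the first term of \eqref{eq-three} by parts. There are no boundary
terms, because $\chi'(z/D)=0$ at $z=-D$ and at $z=2$. Using $|w|\le C$,
$|z'|\le V$ and $|\Pi|^2\le CD/\ga$, we find
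\begin{align*}
\Bigl|\int_\Pi D^{-1}\chi'(z/D)\,w'\ph^2\Bigr|
&\le C\int_\Pi\Bigl(\frac V{D^2}\,\ph^2+\frac1D\,|\ph\ph'|\Bigr)\\
&\le C\Bigl(\frac V{\ga D}+\frac1{\sqrt{\ga D}}\Bigr)\CE\le\frac CN\,\CE .
\end{align*}

The second term of \eqref{eq-three} is nonnegative outside $E$. By
Proposition~\ref{prop-exit}, $E$ is covered by at most two subintervals of $\Pi$
with disjoint interiors, each of length at most $T$ and containing an outer
endpoint. Cut one of them into short pieces. All of these except possibly the
last satisfy $\int_IG(z)=\eta$. On the last one, Proposition~\ref{prop-piece}
and \eqref{eq-CS} give
\[
C\ga\int_{E\cap I}\ph^2\le C\ga NT\,\CE=CN^{-2}\CE .
\]
On any other piece $I$ we use the convexity of the conformal factor: by
\eqref{eq-G}, $\int_IG'(z)\,ds\ge\eta$. Let $\mu=\min_I\ph^2$. Then
$\mu\le\ph^2\le2\mu+2T\int_I\ph'^2$ on $I$, so by Proposition~\ref{prop-piece}
\begin{align*}
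\int_I\bigl(G'(z)-C\ga\mathbf 1_E\bigr)\ph^2
&\ge\mu\,(\eta-C\ga N)-C\ga NT\int_I\ph'^2\\
&\ge-CN^{-2}\int_I\ph'^2 .
\end{align*}
Adding over all pieces, we see that the second term has integral at least
$-CN^{-2}\CE$. This proves \eqref{eq-goal}.
\end{proof}

\subsection{Simplicity}

\begin{theorem}\label{th-simple}
For $N$ large enough, $(M_N,g)$ is simple.
\end{theorem}

\begin{proof}
The boundary is strictly convex by Proposition~\ref{prop-minimal}. Let $\si$ be
a maximal geodesic, not reduced to a point. Each of its passages is bounded and
contains an end of $\si$. So either $\si$ consists of a single passage with two
outer endpoints, or it meets the core in a single arc, possibly a point. That
arc is a geodesic of $(M,g_0)$, hence has finite length, and it is preceded and
followed by one passage. In both cases $\si$ has finite length.

Let $J\not\equiv0$ be a normal field along $\si$ which vanishes at both ends. In
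the first case $\CI(J)>0$ by Proposition~\ref{prop-index}. In the second case,
let $\si_0$ be the geodesic of $(M_1,g_0)$ which coincides with $\si$ near the
arc in the core. The two passages $\Pi_1,\Pi_2$ last $O^*(\ep)$ in the time $t$,
so $\si_0$ is defined on the whole parameter interval of $\si$. Choose parallel
orthonormal normal frames along $\si$ and $\si_0$ which agree in the core, and
let $J_0$ be the field along $\si_0$ with the same components as $J$. Then
$|\nabla_tJ_0|=|\nabla_tJ|$ and
\[
\CI(J)=\CI_0(J_0)+\int_{\Pi_1\cup\Pi_2}\bigl(\CR_0(J_0)-\CR(J)\bigr)\,dt,
\]
where the subscript $0$ refers to $g_0$. The curvature of $g_0$ is bounded, so
\eqref{eq-CS} shows that the integral of $\CR_0(J_0)$ is
$O^*(\ep^2)\int|\nabla_tJ|^2dt$. With the constant $\theta>0$ given for
$(M_1,g_0)$ by Lemma~\ref{lem-coercive} in the appendix, and with
Proposition~\ref{prop-index}, we conclude that
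\[
\CI(J)\ge\bigl(\theta-C/N\bigr)\int|\nabla_tJ|^2\,dt>0 .
\]
A field on a subsegment can be extended by zero, so all index forms are positive
definite. Thus there are no conjugate points.
\end{proof}

\section{Proof of Theorem \ref{th-main}}

We first need a simple manifold with a prescribed boundary. The argument is the
slow warping of Farrell and Jones \cite{FJ}.

\begin{lemma}\label{lem-fill}
Every Riemannian metric $h$ on $\Sph^{n-1}$ is the boundary metric of a simple
manifold.
\end{lemma}

\begin{proof}
Let $\bar k_\tau$, $\tau\in\R$, be a smooth family of metrics on $\Sph^{n-1}$,
equal to the unit round metric for $\tau\le1$ and to $h$ for $\tau\ge2$. For
large $\Lambda$ consider, in polar coordinates on $\R^n$, the complete metric
\[
dr^2+(\sinh r)^2\,\bar k_{r/\Lambda}.
\]
It is hyperbolic for $r\le\Lambda$. For $r\ge\Lambda$, the shape operator of the
leaves is $\mathrm{Id}+O(1/\Lambda)$, its radial and tangential derivatives are
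$O(1/\Lambda)$, and the intrinsic curvature of the leaves is
$O(e^{-2\Lambda})$. By the Riccati, Codazzi and Gauss equations, all sectional
curvatures are $-1+O(1/\Lambda)<0$. The geodesic ball $\{r\le2\Lambda\}$ is
therefore simple. It remains to divide the metric by $(\sinh2\Lambda)^2$.
\end{proof}

Embed $S$ smoothly in $\Sph^{n-1}$. There is a metric $h$ on $\Sph^{n-1}$ which
induces the given metric on $S$ and for which $S$ is totally geodesic. If
$d=n-1$ there is nothing to prove. Otherwise, identify a tubular neighborhood of
$S$ with the normal bundle, extend the metric of $S$ to it, and average the
extension under the map $-1$ on the fibers. Then $S$ is the fixed set of an
isometry. A partition of unity gives a metric on the sphere which agrees with
this one near $S$.

Let $(M,g_0)$ be a simple manifold with boundary $(\Sph^{n-1},h)$, given by
Lemma~\ref{lem-fill}. By Proposition~\ref{prop-minimal} and
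Theorem~\ref{th-simple}, $(M_N,g)$ satisfies the first assertion, with strict
stability when $d=n-1$.

For the second assertion we use a theorem of Chen, Erchenko and Gogolev
\cite[Theorem A]{CEG}: \emph{a compact Riemannian manifold without conjugate
points, whose boundary components are strictly convex and diffeomorphic to
spheres, and whose trapped set is hyperbolic (possibly empty), embeds
isometrically with codimension zero in a closed Riemannian manifold with Anosov
geodesic flow.} It applies to the simple ball $(M_N,g)$. A closed manifold with
Anosov geodesic flow has no conjugate points (Klingenberg \cite{Klingenberg}).

The universal cover of this closed manifold is complete, has no conjugate
points, and is diffeomorphic to $\R^n$ through the exponential map. The ball
$M_N$ lifts to it isometrically. This gives the third assertion. \qed

\section{The space of simple metrics}

The construction applies to any simple metric, and changes it very little.

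\begin{theorem}\label{th-dense}
Let $(M,g_0)$ be a simple manifold of dimension $n\ge3$, and let $U$ be a
neighborhood of $\partial M$. There are simple metrics $g_N$ on $M$, equal to
$g_0$ outside $U$, such that:
\begin{enumerate}
\item $g_N\to g_0$ uniformly and in $W^{1,p}$ for every $p<\infty$;
\item the interior of $(M,g_N)$ contains a strictly stable embedded minimal
hypersurface isometric to the boundary of $(M,g_0)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $S=\Si=\partial M$ in Section~\ref{sec-metric}. Fix a smooth function
$\psi$ with $\psi(0)=1$, supported in so small an interval that the formula
$\Phi_N(x,r)=(x,r+2\de\psi(r))$ extends by the identity outside $U$. For large
$N$ this is a diffeomorphism $M\to M_N$, and it tends smoothly to the inclusion
of $M$ in $M_1$. Put $g_N=\Phi_N^*g$. Simplicity and the second assertion follow
from Theorem~\ref{th-simple} and Proposition~\ref{prop-minimal}.

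By \eqref{eq-sizes}, the tensor $g-g_0$ is $O^*(\ep^2)$ and its first
derivatives are $O^*(1)$. It is supported in the collar, whose volume is
$O^*(\ep^2)$. So its $W^{1,p}$ norm is $O^*(\ep^{2/p})$, which tends to zero.
\end{proof}

\begin{remark}
Both restrictions are needed. If $n=2$, a closed minimal hypersurface is a
closed geodesic. If $g_0$ has a strictly convex function, as the Euclidean ball
does, that function stays strictly convex for all metrics close to $g_0$ in
$W^{1,\infty}$, and these metrics have no closed minimal submanifold of positive
dimension.
\end{remark}

Call a $C^2$ function $f$ {\bf strictly mean convex} if, at every point,
$\Hess f$ has positive trace on each hyperplane contained in $\ker df$. Strictly
convex functions have this property. So do functions without critical points
whose level sets have positive mean curvature.

\begin{corollary}\label{cor-mean}
Let $n\ge3$. Among the simple metrics on the closed $n$-ball, those which admit
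no strictly mean convex function contain a set which is open for the $C^1$
topology and dense for the $W^{1,p}$ topology, for every $p<\infty$.
\end{corollary}

\begin{proof}
Consider the simple metrics for which some smooth compact domain $\Omega$ in the
interior has $H<0$ on $\partial\Omega$, with respect to the outer normal $\nu$.
This condition is $C^1$-open. The metrics $g_N$ of Theorem~\ref{th-dense}
satisfy it: $H=0$ and $\partial_rH>0$ at $r=0$, so $H<0$ on the leaves with
small negative $r$.

For such a metric, let $f$ be a $C^2$ function and consider a point where
$f|_\Omega$ is maximal. If the point is interior to $\Omega$, then $df=0$ and
$\Hess f\le0$ there. If it lies on $\partial\Omega$, then $\nabla f=\lambda\nu$
with $\lambda\ge0$, and
\[
\tr_{T\partial\Omega}\Hess f=\Delta_{\partial\Omega}f+\lambda H\le0 .
\]
In neither case is $f$ strictly mean convex.
\end{proof}

\section{Appendix}

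We include a proof of the uniform bound used in Theorem~\ref{th-simple}.

\begin{lemma}\label{lem-coercive}
For every simple manifold there is $\theta>0$ such that
$\CI(J)\ge\theta\int|\nabla_tJ|^2dt$ for all geodesic segments and all normal
fields $J$ vanishing at the ends.
\end{lemma}

\begin{proof}
The inequality is invariant under affine changes of parameter, so we
parametrize the segments by $[0,1]$. We allow constant segments, and fields that
are not normal. Lengths of geodesics are bounded, since otherwise compactness
would give a geodesic that never leaves the manifold. Hence the pairs formed by
a segment and an orthonormal frame at its origin make up a compact set.

In the corresponding parallel frame, the index form is a quadratic form on
$H^1_0([0,1],\R^n)$ which depends continuously, in norm, on the pair. It is
positive definite because there are no conjugate points, and it is a compact
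perturbation of $\int|\nabla_tJ|^2dt$. Its infimum on
$\{\int|\nabla_tJ|^2dt=1\}$ is therefore positive. This infimum is a continuous
function on a compact set, and we take its minimum for $\theta$.
\end{proof}

\end{document}
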